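\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introq}[introthm]{Question}
\newtheorem{introcor}[introthm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[Spectral gap for totally geodesic submanifolds]{A uniform spectral gap for totally geodesic submanifolds of closed hyperbolic manifolds}
\author{Claude}
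\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the closed totally geodesic submanifolds of dimension at least $n/2+1$ in a closed hyperbolic $n$-manifold have a uniform spectral gap. In particular, for $n\geqslant4$ the totally geodesic hypersurfaces form a family of expanders. For congruence manifolds this follows from property $(\tau)$. Our result needs no congruence or arithmeticity hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Selberg \cite{Se} proved that the first positive Laplace eigenvalue $\lambda_1$ of a congruence modular curve is at least $3/16$. Through the work of Gelbart--Jacquet \cite{GJ}, Burger--Sarnak \cite{BS} and Clozel \cite{Cl}, a bound of this kind is now known for congruence hyperbolic manifolds of every dimension. It applies simultaneously to all the closed totally geodesic submanifolds of dimension at least two in a congruence manifold. This uniformity is the spectral input to the effective equidistribution theorem of Einsiedler--Margulis--Venkatesh \cite{EMV}, which is accordingly stated for congruence lattices. In this paper we show that, above the middle dimension, the same uniformity holds in \emph{every} closed hyperbolic manifold.

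To state the problem, let $M=\Gamma_0\backslash\Hy^n$ be a closed hyperbolic manifold. We call a totally geodesic subspace $P\subseteq\Hy^n$ \emph{periodic} if its stabilizer $\Gamma_{0,P}$ in $\Gamma_0$ acts cocompactly on it. A \emph{closed totally geodesic submanifold} of $M$ is the immersed manifold
\[
Y=\Gamma_{0,P}\backslash P
\]
attached to a periodic subspace $P$. We divide by the full stabilizer, so further covers of $Y$ are not counted.

\begin{introq}\label{Q}
Is $\lambda_1(Y)$ bounded away from zero as $Y$ runs over the closed totally geodesic submanifolds of $M$ of a given dimension $m\geqslant2$?
\end{introq}

By a theorem of Bader--Fisher--Miller--Stover \cite{BFMS}, a non-arithmetic manifold has only finitely many maximal submanifolds of this kind. The question is therefore about arithmetic manifolds which are not congruence. These exist in every dimension, with infinitely many totally geodesic hypersurfaces: one may take large cyclic covers of the manifolds of Millson \cite{Mi}. As far as we know, the bounds previously available in this case all decay with the volume, as does Schoen's general estimate $\lambda_1(Y)\gg\vol(Y)^{-2}$ for $m\geqslant3$ \cite{Sc}.

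If $M$ is arithmetic, then each $Y$ is, up to a finite cover, a cover of bounded degree of a congruence manifold. This fact alone does not give a uniform gap. Indeed, a non-separating totally geodesic hypersurface in one of Millson's manifolds lifts to congruence covers of arbitrarily large volume, and the double covers dual to these lifts have $\lambda_1\to0$. One has to use that all the covers in Question~\ref{Q} are induced by a single cover of the ambient manifold.

Our main result is the following.

\begin{introthm}\label{thmA}
Let $M$ be a closed hyperbolic $n$-manifold. There is a constant $c(M)>0$ such that
\[
\lambda_1(Y)\geqslant c(M)
\]
for every closed totally geodesic submanifold $Y$ of $M$ with $\dim Y\geqslant n/2+1$.
\end{introthm}

For $n\geqslant4$ this includes all hypersurfaces. It has the following geometric consequence.

\begin{introcor}\label{corA}
There is a constant $c'(M)>0$ such that every $Y$ as in Theorem~\ref{thmA} has the following properties.
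\begin{enumerate}
\item The Cheeger constant of $Y$ is at least $c'(M)$.
\item If $\xi\in H^1(M,\Z/2\Z)$ and $\xi|_Y\neq0$, then every closed smooth hypersurface of $Y$ dual to $\xi|_Y$ has area at least $c'(M)\vol(Y)$.
\end{enumerate}
\end{introcor}

We do not answer Question~\ref{Q} for $m<n/2+1$, and in particular not for surfaces in $3$-manifolds. We do not treat manifolds with cusps, and our constants are not effective.

The proof rests on the self-intersections of $Y$, which have dimension $2m-n\geqslant 2$. Suppose that $Y$ lies in a congruence manifold, and that its preimage in a fixed finite cover has a very small eigenvalue $\lambda>0$. We round an eigenfunction to a labelling with finitely many values. Along a segment of length $R$, the label changes with probability comparable to $R\lambda$. Where two sheets of $Y$ cross, we ask whether their labels agree. The answer is a function on the congruence manifold along which they cross, so property $(\tau)$ shows that it changes with probability $O(\lambda)$, however long the segment. On the other hand, $Y$ equidistributes, so a change of label on one sheet is almost never matched by a change on the other. The answer must therefore change with probability $\gg R\lambda$, which is a contradiction for large $R$.

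Both steps have relatives in combinatorics. The rounding is in the spirit of the analysis of unique games on expanders \cite{AKK}. The comparison of local data along overlaps is in the spirit of the plane-versus-plane test \cite{RS} and of local-to-global arguments for cosystolic expansion \cite{KKL}. No result from these works is used.

The paper is organized as follows. Section~\ref{sec:orbits} collects what we need from spectral theory and homogeneous dynamics. In Section~\ref{sec:labels} we construct the labellings and show that their level sets equidistribute. In Section~\ref{sec:cross} we study self-intersections and prove Theorem~\ref{thm:key}, our main technical result. Theorem~\ref{thmA} and Corollary~\ref{corA} are deduced in Section~\ref{sec:appl}.

\section{Closed orbits}\label{sec:orbits}

Until Section~\ref{sec:appl} we fix integers $n$ and $m$ such that
\[
k:=n-m\geqslant1,\qquad l:=2m-n\geqslant2.
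\]

\subsection{Notation}
Let $e_0,\dots,e_n$ be an orthogonal basis of Minkowski space, with $e_0$ of norm $-1$ and the others of norm $1$. Put $G=\SO(n,1)^\circ$, and write $|g|$ for the distance from $e_0$ to $ge_0$ in $\Hy^n$. For $j\leqslant n$ we identify $\Hy^j$ with the subspace of $\Hy^n$ lying in the span of $e_0,\dots,e_j$. Set
\[
H=\SO(m,1)^\circ\times\SO(k),\qquad L=\SO(l,1)^\circ\subseteq H.
\]
Thus $H$ is the identity component of the stabilizer of $\Hy^m$. For $J\in\{H,L\}$, let $K_J$ be the stabilizer of $e_0$ in $J$. We fix a Haar measure on $J$, and a continuous probability density $\beta_J$ on $J$ which depends only on $|\cdot|$, is positive at the identity, and vanishes where $|\cdot|\geqslant1$. Groups act on functions by right translation: $(g\varphi)(x)=\varphi(xg)$.

Let $\Gamma\subseteq G$ be a cocompact lattice. A subspace $x\Hy^m$ is periodic if and only if the orbit $\Omega=\Gamma\backslash\Gamma xH$ is compact. In that case the preimage $\widetilde\Omega\subseteq G$ of $\Omega$ is a locally finite union of left $H$-cosets. We write $\mu$ for the $H$-invariant probability measure on $\Omega$, and $\widetilde\mu$ for its $\Gamma$-invariant lift to $G$. On each coset in $\widetilde\Omega$, the measure $\widetilde\mu$ is Haar measure divided by $\vol(\Omega)$. We normalize the Haar measure $dg$ on $G$ so that $\Gamma\backslash G$ has volume one.

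For a compact set $B\subseteq G$, the fibres of $yB\to\Gamma\backslash G$ have size bounded by a number $N(B)$ which is independent of $y\in G$. Hence
\begin{equation}\label{eq:mult}
\widetilde\mu(yB\cap A)\leqslant N(B)\,\mu(\Gamma\backslash A)
\end{equation}
for every $\Gamma$-invariant Borel set $A\subseteq G$.

\subsection{Spherical functions}
For $\lambda\geqslant0$, let $\omega_\lambda(t)$ be the radial eigenfunction of the Laplacian on $\Hy^m$ with eigenvalue $\lambda$ and $\omega_\lambda(0)=1$. Averaging over spheres of radius $t$ multiplies any eigenfunction of eigenvalue $\lambda$ by $\omega_\lambda(t)$. We have $|\omega_\lambda|\leqslant1$, and the radial differential equation gives
\[
1-\omega_\lambda(t)=\lambda\int_0^t(\sinh r)^{1-m}\int_0^r(\sinh s)^{m-1}\omega_\lambda(s)\,ds\,dr.
\]
Let $\psi(t)$ be this double integral with $\omega_\lambda$ replaced by $1$. The function $\psi$ is increasing and unbounded, since $\psi'(t)\to1/(m-1)$. The formula gives the upper bound below, and inserting that bound into the formula gives the lower one:
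\begin{equation}\label{eq:sph}
\lambda\psi(t)\bigl(1-\lambda\psi(t)\bigr)\leqslant1-\omega_\lambda(t)\leqslant\lambda\psi(t).
\end{equation}

\subsection{Congruence lattices}
Let $\mathbf S$ be a simply connected, almost $\Q$-simple group, equipped with a surjection $\mathbf S(\R)\to\Isom(\Hy^j)^\circ$ with compact kernel, where $j\geqslant2$. We call the image of a congruence subgroup of $\mathbf S(\Q)$ a \emph{congruence lattice}. We use property $(\tau)$ in the following uniform form; see \cite{Se,GJ,BS,Cl}, and \cite[\S6]{EMV} for the uniformity in $\mathbf S$.

\begin{theorem}[Property $(\tau)$]\label{thm:tau}
For every $N$ there is a constant $\tau(N)>0$ such that $\lambda_1(\Lambda\backslash\Hy^j)\geqslant\tau(N)$ for every congruence lattice $\Lambda$ arising from a group $\mathbf S$ of dimension at most $N$.
\end{theorem}

\begin{lemma}\label{lem:gap}
Let $\Gamma\subseteq G$ be a cocompact congruence lattice, and let $J\in\{H,L\}$. There is a constant $C_0$ such that, for every compact $J$-orbit in $\Gamma\backslash G$ and every $L^2$-function $\varphi$ on it with mean value $\overline\varphi$,
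\[
\|\varphi-\overline\varphi\|^2\leqslant C_0\int_J\beta_J(s)\,\|s\varphi-\varphi\|^2\,ds.
\]
\end{lemma}

\begin{proof}
Write $\Gamma=\pi(\Gamma_1)$, where $\pi:\mathbf G(\R)\to G$ is the defining surjection and $\Gamma_1\subseteq\mathbf G(\Q)$ is a congruence subgroup. Let the orbit be $\Gamma\backslash\Gamma xJ$, and put $\Lambda=\Gamma\cap xJx^{-1}$ and $P=xJe_0$. We first bound $\lambda_1(\Lambda\backslash P)$.

Let $\mathbf S_0$ be the identity component of the Zariski closure of $\Gamma_1\cap\pi^{-1}(\Lambda)$. It is a $\Q$-group, and it is reductive because $\mathbf G$ is anisotropic. We have $\pi(\mathbf S_0(\R)^\circ)\subseteq xJx^{-1}$. The resulting map $\mathbf S_0(\R)^\circ\to\Isom(P)^\circ$ has compact kernel, and it is onto by the Borel density theorem. Let $\mathbf S$ be the simply connected cover of the almost $\Q$-simple factor of $\mathbf S_0$ which acts nontrivially on $P$. The inverse image of $\Gamma_1$ in $\mathbf S(\Q)$ is a congruence subgroup, and it maps into $\Lambda$ because $\mathbf S(\R)$ is connected. So $\Lambda\backslash P$ is finitely covered by a congruence quotient, and
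\[
\lambda_1(\Lambda\backslash P)\geqslant\tau(\dim\mathbf G).
\]

Now let $T$ be the self-adjoint operator $\varphi\mapsto\int\beta_J(s)\,s\varphi\,ds$. It vanishes on the orthogonal complement of the $K_J$-invariant functions. It multiplies a Laplace eigenfunction on $\Lambda\backslash P$ of eigenvalue $\lambda$ by the spherical transform of $\beta_J$ at $\lambda$. This transform is continuous, is less than $1$ for $\lambda>0$, and tends to $0$ at infinity. Hence $T\leqslant1-\delta$ on functions of mean zero, with $\delta>0$ independent of the orbit. The integral in the statement equals $2\langle(1-T)\varphi,\varphi\rangle$, and the lemma follows.
\end{proof}

\subsection{Equidistribution}
The next statement is a standard consequence of the theorems of Ratner \cite{Ra} and Mozes--Shah \cite{MS}. We include the deduction.

\begin{proposition}\label{prop:MS}
Let $\Gamma\subseteq G$ be a cocompact lattice and let $P_i=x_i\Hy^m$ be periodic subspaces. Assume that no proper periodic subspace of $\Hy^n$ contains a $\Gamma$-translate of $P_i$ for infinitely many $i$. Then the measures $\mu_i$ on $\Gamma\backslash\Gamma x_iH$ converge to the Haar probability measure on $\Gamma\backslash G$.
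\end{proposition}

\begin{proof}
Put $H_0=\SO(m,1)^\circ$. By \cite{Ra}, the closure of $\Gamma\backslash\Gamma x_iH_0$ is the support of an $H_0$-invariant ergodic probability measure $\mu_i^0$. This measure is also ergodic for the nontrivial unipotent one-parameter subgroups of $H_0$ \cite{Mo}. Since $\mu_i$ is the average of $\mu_i^0$ under $\SO(k)$, it suffices to show that every limit of the $\mu_i^0$ is Haar measure.

Pass to a convergent subsequence. By \cite[Thm.~1.1]{MS}, the limit is the invariant measure on a compact orbit $\Gamma\backslash\Gamma xH'$ of a closed connected subgroup $H'\supseteq H_0$, and there are $g_i\to1$ such that
\[
x_iH_0\subseteq\Gamma xH'g_i\qquad\text{for all large }i.
\]
In particular $g_iH_0g_i^{-1}\subseteq H'$. The group $H'$ fixes no point of $\Hy^n\cup\partial\Hy^n$. By the classification of such connected groups \cite{CG}, it preserves a totally geodesic subspace $P'$ and induces all of $\Isom(P')^\circ$ on it. Thus $xP'$ is periodic. Every subspace invariant under $g_iH_0g_i^{-1}$ contains $g_i\Hy^m$, so $g_i\Hy^m\subseteq P'$. Hence a $\Gamma$-translate of $P_i$ lies in $xP'$ for all large $i$. The hypothesis forces $P'=\Hy^n$, that is, $H'=G$.
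\end{proof}

\section{Small eigenvalues and labellings}\label{sec:labels}

In this section and the next, $\Gamma\subseteq G$ is a torsion-free cocompact congruence lattice, and $\Gamma'$ is an \emph{arbitrary} normal subgroup of finite index $d$. Put $Q=\Gamma/\Gamma'$. Unless otherwise indicated, constants depend only on $\Gamma$, $\Gamma'$, $m$ and the auxiliary functions that we fix.

For a compact $H$-orbit $\Omega\subseteq\Gamma\backslash G$, put $\Omega'=\Gamma'\backslash\widetilde\Omega$, and let $\mu'$ be the probability measure on $\Omega'$ proportional to the lift of $\mu$. The quotient $\Omega'/K_H$ is a closed, possibly disconnected, hyperbolic $m$-manifold. We denote its least positive Laplace eigenvalue by $\lambda(\Omega)$.

\subsection{Rounding an eigenfunction}
The group $\Gamma$ acts by left translation on the set $2^Q$ of subsets of $Q$. A \emph{labelling} of $\Omega$ is a $\Gamma$-equivariant Borel map $b:\widetilde\Omega\to2^Q$. For $h\in H$ we put
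\[
p(h)=\mu\{y:\ b(yh)\neq b(y)\},
\]
which makes sense because the condition is $\Gamma$-invariant.

\begin{proposition}\label{prop:round}
There are constants $\lambda_0,c_1,C_1>0$ with the following property. If $\lambda=\lambda(\Omega)\leqslant\lambda_0$, then there are a labelling $b$ of $\Omega$ and a $\Gamma$-orbit $\cO\subseteq2^Q$ such that:
\begin{enumerate}
\item $p(h)\leqslant C_1\bigl(1+\psi(|h|)\bigr)\lambda$ for all $h\in H$;
\item $p(h)\geqslant c_1\psi(|h|)\lambda$ whenever $\psi(|h|)\lambda\leqslant1/2$;
\item $\mu\{y:\ b(y)\notin\cO\}\leqslant C_1\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f$ be a real eigenfunction of eigenvalue $\lambda$, viewed as a $K_H$-invariant function of norm one in $L^2(\mu')$. It has mean zero, and by \eqref{eq:sph}
\begin{equation}\label{eq:energy}
\|hf-f\|^2=2\bigl(1-\omega_\lambda(|h|)\bigr)\leqslant2\psi(|h|)\lambda.
\end{equation}
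For $y\in\widetilde\Omega$, let $f_1(y)\leqslant\dots\leqslant f_d(y)$ be the numbers $f(\gamma^{-1}y)$, $\gamma\in Q$, in increasing order. The $f_j$ are functions on $\Omega$. Sorting does not increase Euclidean distances, so
\[
\sum_j\|hf_j-f_j\|^2_{L^2(\mu)}\leqslant d\,\|hf-f\|^2_{L^2(\mu')}.
\]
Let $t_j$ be the mean of $f_j$. Lemma~\ref{lem:gap} and \eqref{eq:energy} give
\begin{equation}\label{eq:var}
\sum_j\|f_j-t_j\|^2\ll\lambda.
\end{equation}
We have $t_1\leqslant\dots\leqslant t_d$, $\sum t_j=0$ and $\sum t_j^2=d-O(\lambda)$. If $\lambda_0$ is small, it follows that $t_d-t_1\geqslant1/2$. So there is an index $r$ with $t_{r+1}-t_r\geqslant1/(2d)$. Put $t=(t_r+t_{r+1})/2$ and
\[
b(y)=\{\gamma\in Q:\ f(\gamma^{-1}y)>t\}.
\]
This is a labelling. Let $\mathcal G\subseteq\Omega$ be the set where $|f_j-t_j|<1/(8d)$ for all $j$. By \eqref{eq:var}, its complement has measure $O(\lambda)$.

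(1) Over $\mathcal G$, every value of $f$ is at distance at least $1/(8d)$ from $t$. Thus if $y$ lies over $\mathcal G$ and $b(yh)\neq b(y)$, then $|f(\gamma^{-1}yh)-f(\gamma^{-1}y)|\geqslant1/(8d)$ for some $\gamma$. Now apply \eqref{eq:energy} and Chebyshev's inequality.

(2) Let $\chi$ be the indicator function of $\{f>t\}\subseteq\Omega'$. On $\mathcal G$ we have $f_j>t$ exactly for $j>r$, so the Cauchy--Schwarz inequality gives
\[
\langle\chi,f\rangle=\frac1d\sum_{j>r}t_j+O(\sqrt\lambda)
=\frac1{d^2}\sum_{j'\leqslant r<j}(t_j-t_{j'})+O(\sqrt\lambda)\geqslant\frac1{4d^3}
\]
for small $\lambda_0$. Let $A$ be the operator of averaging over spheres of radius $|h|$ on $\Omega'/K_H$. It is a self-adjoint contraction, and $Af=\omega_\lambda(|h|)f$. Since $\chi$ is $K_H$-invariant,
\[
p(h)\geqslant\|h\chi-\chi\|^2=2\langle(1-A)\chi,\chi\rangle\geqslant2\bigl(1-\omega_\lambda(|h|)\bigr)\langle\chi,f\rangle^2.
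\]
The claim follows from the lower bound in \eqref{eq:sph}.

(3) Choose an orbit $\cO$ for which $v=\mu\{b\in\cO\}$ is at least $2^{-d}$. The indicator function $\varphi$ of $\{b\in\cO\}$ is a function on $\Omega$ with $\|h\varphi-\varphi\|^2\leqslant p(h)$. Lemma~\ref{lem:gap} and (1) give $v(1-v)\ll\lambda$, and hence $1-v\ll\lambda$.
\end{proof}

\subsection{Equidistribution of the labels}\label{subsec:seq}
We call a sequence $(\Omega_i)$ of compact $H$-orbits in $\Gamma\backslash G$ \emph{degenerate} if $\mu_i$ converges to Haar measure and $\lambda(\Omega_i)\to0$. Our aim is to show that there is no such sequence.

Given a degenerate sequence, put $\varepsilon_i=\lambda(\Omega_i)$. After passing to a subsequence, Proposition~\ref{prop:round} provides labellings $b_i$, with associated functions $p_i$, for which the orbit $\cO$ does not depend on $i$. For $\sigma\in\cO$, let $\widetilde\mu_{i,\sigma}$ be the restriction of $\widetilde\mu_i$ to $\{b_i=\sigma\}$.

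\begin{lemma}\label{lem:labels}
For every $\sigma\in\cO$ and $\varphi\in C_c(G)$,
\[
\int\varphi\,d\widetilde\mu_{i,\sigma}\longrightarrow\frac1{|\cO|}\int\varphi\,dg.
\]
The convergence is uniform over any bounded equicontinuous family of functions supported in a fixed compact set.
\end{lemma}

\begin{proof}
We have $\widetilde\mu_i\to dg$ vaguely. Consider any subsequence along which each $\widetilde\mu_{i,\sigma}$ has a vague limit $\eta_\sigma$. By Proposition~\ref{prop:round}(3) and \eqref{eq:mult}, we have $\sum_\sigma\eta_\sigma=dg$. In particular each $\eta_\sigma$ is absolutely continuous. By Proposition~\ref{prop:round}(1), $p_i(h)\to0$ for every $h\in H$, so \eqref{eq:mult} shows that $\eta_\sigma$ is right $H$-invariant. Equivariance of the labellings gives $\gamma\eta_\sigma=\eta_{\gamma\sigma}$ for $\gamma\in\Gamma$, so $\eta_\sigma$ is left $\Gamma'$-invariant.

By Moore's theorem \cite{Mo}, the noncompact subgroup $H$ acts ergodically on $\Gamma'\backslash G$. Therefore $\eta_\sigma$ is a multiple of $dg$. The multiples are equal, since $\Gamma$ is transitive on $\cO$. The uniformity follows from the Arzel\`a--Ascoli theorem and \eqref{eq:mult}.
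\end{proof}

\section{Self-intersections}\label{sec:cross}

\subsection{Pairs of subspaces}
Put
\[
\Theta=\{\theta\in\R^k:\ 0<\theta_1<\dots<\theta_k<\pi/2\}.
\]
For $\theta\in\Theta$, let $r_\theta\in G$ rotate the plane spanned by $e_{l+j}$ and $e_{m+j}$ through the angle $\theta_j$, for $1\leqslant j\leqslant k$, and fix $e_0,\dots,e_l$. Thus $\Hy^m\cap r_\theta\Hy^m=\Hy^l$. Let $D$ be the finite group of maps which fix $e_0,\dots,e_l$ and multiply both $e_{l+j}$ and $e_{m+j}$ by a sign $\delta_j$, with $\prod_j\delta_j=1$. The group $L^+=L\times D$ lies in $H$ and commutes with every $r_\theta$. We fix a Haar measure on it.

\begin{lemma}\label{lem:slice}
Let $L^+$ act on $H\times\Theta\times H$ by $s\cdot(u,\theta,u')=(su,\theta,su')$. The map $(u,\theta,u')\mapsto u^{-1}r_\theta u'$ induces a homeomorphism from the quotient onto an open subset of $G$.
\end{lemma}

\begin{proof}
Let $V$ be the span of $e_{m+1},\dots,e_n$. For $g\in G$, consider the endomorphism of $V$ obtained by projecting orthogonally to $gV$ and back. Its eigenvalues depend only on $HgH$. For $g=r_\theta$ they are the distinct numbers $\cos^2\theta_j$, with eigenvectors $e_{m+j}$. So the double coset $Hr_\theta H$ determines $\theta$.

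An element of $H\cap r_\theta Hr_\theta^{-1}$ commutes with this endomorphism, so it multiplies each $e_{m+j}$ by a sign $\delta_j$. It multiplies the projection of $e_{m+j}$ to $r_\theta V$ by the same sign, and hence also $e_{l+j}$. It follows that
\begin{equation}\label{eq:stab}
H\cap r_\theta Hr_\theta^{-1}=L^+,
\end{equation}
and the induced map is injective. Since $\dim H-\dim L=km$ and $\dim G-\dim H=k(m+1)$, its source is a manifold of the same dimension as $G$. The lemma follows by invariance of domain.
\end{proof}

Fix a nonzero function $\rho\in C_c(\Theta)$ with $\rho\geqslant0$, and write $\beta=\beta_H$. For $g=u^{-1}r_\theta u'$, $a\in L$ and $h,h'\in H$, define
\begin{align*}
\kappa(g)&=\rho(\theta)\int_{L^+}\beta(su)\,\beta(su')\,ds,\\
\kappa_a(g;h,h')&=\rho(\theta)\int_{L^+}\beta(su)\,\beta(su')\,\beta(a^{-1}suh)\,\beta(a^{-1}su'h')\,ds,
\end{align*}
and let both vanish for all other $g$. By Lemma~\ref{lem:slice}, these are well-defined continuous functions with compact support on $G$ and on $G\times H\times H$, respectively. They satisfy
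\begin{equation}\label{eq:kappa}
0\leqslant\kappa_a(g;h,h')\leqslant\|\beta\|_\infty^2\,\kappa(g),\qquad\iint\kappa_a(g;h,h')\,dh\,dh'=\kappa(g),
\end{equation}
and
\begin{equation}\label{eq:supp}
\kappa_a(g;h,h')\neq0\quad\Longrightarrow\quad |a|-2\leqslant|h|,|h'|\leqslant|a|+2.
\end{equation}
We put $Z=\int\kappa\,dg$. This number is positive and does not involve $a$.

\subsection{The space of crossings}
For a compact $H$-orbit $\Omega$, set
\[
\widetilde\cP=\{(x,\theta)\in\widetilde\Omega\times\operatorname{supp}\rho:\ xr_\theta\in\widetilde\Omega\},\qquad\cP=\Gamma\backslash\widetilde\cP.
\]
The space $\cP$ is compact, and $L^+$ acts on it by $(x,\theta)s=(xs,\theta)$.

Let $C,C'$ be $H$-cosets in $\widetilde\Omega$ with $C^{-1}C'=Hr_\theta H$ for some $\theta\in\operatorname{supp}\rho$. By \eqref{eq:stab}, the set $\{x\in C:\ xr_\theta\in C'\}$ is a single left $L^+$-coset. The space $\widetilde\cP$ is the locally finite disjoint union of these cosets, one for each such pair $(C,C')$. Consequently $\cP$ is a finite union of compact $L$-orbits, each isomorphic to a compact $L$-orbit in $\Gamma\backslash G$.

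We give the coset attached to $(C,C')$ its Haar measure multiplied by $\rho(\theta)\vol(\Omega)^{-2}$. This defines a finite $L$-invariant measure $\nu$ on $\cP$.

Let $h_1,h_2,h_1',h_2'$ be independent random elements of $H$ with density $\beta$. We write $\mathbf E$ and $\mathbf P$ for expectation and probability with respect to them.

\begin{lemma}\label{lem:unfold}
Let $\Psi(y,h,y',h')\geqslant0$ be a Borel function on $\widetilde\Omega\times H\times\widetilde\Omega\times H$, invariant under the diagonal action of $\Gamma$ on $(y,y')$. For every $a\in L$,
\begin{multline*}
\int_\cP\mathbf E\,\Psi\bigl(xh_1,\ h_1^{-1}ah_2,\ xr_\theta h_1',\ h_1'^{-1}ah_2'\bigr)\,d\nu(x,\theta)\\
=\int_\Omega\int_G\iint_{H\times H}\kappa_a(y^{-1}y';h,h')\,\Psi(y,h,y',h')\,dh\,dh'\,d\widetilde\mu(y')\,d\mu(y).
\end{multline*}
\end{lemma}

\begin{proof}
It suffices to prove the corresponding identity of $\Gamma$-invariant measures before dividing by $\Gamma$. We may do so for one pair $(C,C')$ at a time. Pairs which do not occur in $\widetilde\cP$ contribute to neither side. For the other pairs, write $x=x_0s$ with $s\in L^+$, and substitute
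\[
h=h_1^{-1}ah_2,\qquad h'=h_1'^{-1}ah_2',\qquad u=sh_1,\qquad u'=sh_1'.
\]
Since $s$ commutes with $r_\theta$, we have $y=xh_1=x_0u$ and $y'=xr_\theta h_1'=x_0r_\theta u'$. Thus $y^{-1}y'=u^{-1}r_\theta u'$. The density of $(h_1,h_2,h_1',h_2')$ becomes
\[
\beta(s^{-1}u)\,\beta(s^{-1}u')\,\beta(a^{-1}s^{-1}uh)\,\beta(a^{-1}s^{-1}u'h').
\]
Multiplying by $\rho(\theta)$ and integrating over the unimodular group $L^+$ gives $\kappa_a(y^{-1}y';h,h')$. Finally, $\vol(\Omega)^{-2}\,du\,du'=d\widetilde\mu(y)\,d\widetilde\mu(y')$.
\end{proof}

\subsection{Comparison of labels}
The purpose of this subsection is to prove the following result.

\begin{theorem}\label{thm:key}
If the compact $H$-orbits $\Omega_i\subseteq\Gamma\backslash G$ equidistribute, then $\inf_i\lambda(\Omega_i)>0$.
\end{theorem}

\begin{proof}
Otherwise there is a degenerate sequence. We use the notation of \S\ref{subsec:seq}, and let $(\cP_i,\nu_i)$ be the space of crossings of $\Omega_i$. Consider the probability that the two sheets at a crossing carry the same label:
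\[
F_i(x,\theta)=\mathbf P\bigl[b_i(xh_1)=b_i(xr_\theta h_1')\bigr].
\]
Although $b_i$ is only equivariant, $F_i$ is invariant under $\Gamma$. It is therefore a function on $\cP_i$.

For $a\in L$, let $\Delta_i(a)$ be the $\nu_i$-integral of the probability that exactly one of the events
\[
b_i(xh_1)=b_i(xr_\theta h_1'),\qquad b_i(xah_2)=b_i(xar_\theta h_2')
\]
occurs. For fixed $(x,\theta)$ these events are independent, with probabilities $F_i(x,\theta)$ and $F_i(xa,\theta)$. The identity
\[
v(1-w)+w(1-v)=(v-w)^2+v(1-v)+w(1-w)
\]
and the $L$-invariance of $\nu_i$ give
\begin{equation}\label{eq:delta1}
\Delta_i(a)=\|aF_i-F_i\|^2_{L^2(\nu_i)}+\Delta_i(1).
\end{equation}
On the other hand, since $a$ commutes with $r_\theta$, Lemma~\ref{lem:unfold} gives
\begin{equation}\label{eq:delta2}
\Delta_i(a)=\int_{\Omega_i}\int_G\iint\kappa_a(y^{-1}y';h,h')\,\Psi_i(y,h,y',h')\,dh\,dh'\,d\widetilde\mu_i(y')\,d\mu_i(y),
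\end{equation}
where
\[
\Psi_i(y,h,y',h')=\bigl|\one[b_i(y)=b_i(y')]-\one[b_i(yh)=b_i(y'h')]\bigr|.
\]

\smallskip
\emph{Step 1: an upper bound for $|a|\leqslant1$.} We have
\[
\Psi_i(y,h,y',h')\leqslant\one[b_i(yh)\neq b_i(y)]+\one[b_i(y'h')\neq b_i(y')].
\]
Insert this into \eqref{eq:delta2}, and use \eqref{eq:kappa}, \eqref{eq:supp}, and \eqref{eq:mult} with $B=\operatorname{supp}\kappa$. For $|a|\leqslant1$, each of the two terms contributes at most a constant times $\int_{|h|\leqslant3}p_i(h)\,dh$. By Proposition~\ref{prop:round}(1), there is a constant $C_2$ such that
\[
\Delta_i(a)\leqslant C_2\,\varepsilon_i\qquad(|a|\leqslant1).
\]

\smallskip
\emph{Step 2: an upper bound for all $a$.} Let $\overline F_i$ be obtained by averaging $F_i$ over each $L$-orbit in $\cP_i$. We apply Lemma~\ref{lem:gap} with $J=L$ to each of these orbits; this is where $l\geqslant2$ is essential. Summing over the orbits, and using \eqref{eq:delta1} and Step~1, we get
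\[
\|F_i-\overline F_i\|^2\leqslant C_0\int_L\beta_L(s)\,\|sF_i-F_i\|^2\,ds\leqslant C_0C_2\,\varepsilon_i.
\]
As $\overline F_i$ is $L$-invariant, we have $\|aF_i-F_i\|\leqslant2\|F_i-\overline F_i\|$ for every $a\in L$. By \eqref{eq:delta1} again,
\begin{equation}\label{eq:upper}
\Delta_i(a)\leqslant(4C_0+1)\,C_2\,\varepsilon_i\qquad\text{for all }a\in L\text{ and all }i.
\end{equation}

\smallskip
\emph{Step 3: a lower bound.} Fix $a\in L$ with $|a|\geqslant2$ and $c_1\psi(|a|-2)>C_1$, and let $i\to\infty$. In this step the error terms may depend on $a$.

If $b_i(y')=b_i(y)$, $b_i(yh)\neq b_i(y)$ and $b_i(y'h')=b_i(y')$, then $\Psi_i=1$. Let $y$ range over a fixed relatively compact fundamental domain for $\Gamma$. From \eqref{eq:delta2} we obtain
\begin{equation}\label{eq:lower}
\Delta_i(a)\geqslant\int_{\Omega_i}\int_{|h|\leqslant|a|+2}\one\bigl[b_i(y)\in\cO,\ b_i(yh)\neq b_i(y)\bigr]\,\bigl(I_i(y,h)-I_i'(y,h)\bigr)\,dh\,d\mu_i(y),
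\end{equation}
where
\begin{align*}
I_i(y,h)&=\int_G\int_H\kappa_a(y^{-1}y';h,h')\,dh'\,d\widetilde\mu_{i,b_i(y)}(y'),\\
I_i'(y,h)&=\int_G\int_H\kappa_a(y^{-1}y';h,h')\,\one[b_i(y'h')\neq b_i(y')]\,dh'\,d\widetilde\mu_i(y').
\end{align*}
Put $w(h)=\int_G\int_H\kappa_a(g;h,h')\,dh'\,dg$. By \eqref{eq:kappa} and \eqref{eq:supp}, the function $w$ has integral $Z$ and is supported where $|a|-2\leqslant|h|\leqslant|a|+2$.

As $y$ and $h$ vary, the functions $y'\mapsto\int\kappa_a(y^{-1}y';h,h')\,dh'$ form a bounded equicontinuous family with a common compact support. So Lemma~\ref{lem:labels} gives
\[
I_i(y,h)=\frac{w(h)}{|\cO|}+o(1),
\]
uniformly in $h$ and in those $y$ with $b_i(y)\in\cO$. By \eqref{eq:mult}, \eqref{eq:kappa}, \eqref{eq:supp} and Proposition~\ref{prop:round}(1), we also have, uniformly,
\[
I_i'(y,h)\ll\int_{|h'|\leqslant|a|+2}p_i(h')\,dh'=o(1).
\]

For fixed $h$, the $\mu_i$-integral of the indicator function in \eqref{eq:lower} lies between $p_i(h)-C_1\varepsilon_i$ and $p_i(h)$, by Proposition~\ref{prop:round}(3). Since $p_i(h)=O(\varepsilon_i)$ in the range of integration, the two uniform errors above contribute only $o(\varepsilon_i)$ to \eqref{eq:lower}. Thus no rate of equidistribution is needed, and
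\[
\Delta_i(a)\geqslant\frac1{|\cO|}\int_H\bigl(p_i(h)-C_1\varepsilon_i\bigr)\,w(h)\,dh-o(\varepsilon_i).
\]
For large $i$, Proposition~\ref{prop:round}(2) applies on the support of $w$. Since $|\cO|\leqslant d$, we conclude that
\[
\liminf_{i\to\infty}\frac{\Delta_i(a)}{\varepsilon_i}\geqslant\frac Zd\bigl(c_1\psi(|a|-2)-C_1\bigr).
\]

\smallskip
The constants $Z,d,c_1,C_0,C_1,C_2$ do not depend on $a$, and $\psi$ is unbounded. For $|a|$ large enough, the last inequality contradicts \eqref{eq:upper}.
\end{proof}

\section{Applications to closed hyperbolic manifolds}\label{sec:appl}

\subsection{The uniform spectral gap}
To reduce to the arithmetic case we use the following result \cite[Thm.~1.1]{BFMS}.

\begin{theorem}[Bader--Fisher--Miller--Stover]\label{thm:BFMS}
Suppose that a hyperbolic manifold of finite volume contains infinitely many totally geodesic submanifolds of finite volume and dimension at least two which are maximal among the proper ones. Then it is arithmetic.
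\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thmA}]
We shall use repeatedly that $\lambda_1$ does not increase on passing to a connected finite cover. We argue by induction on $n$. For $n\leqslant3$ the only possible submanifold in the stated range is $M$ itself.

Suppose that the theorem fails for $M=\Gamma_0\backslash\Hy^n$. Then there are periodic subspaces $P_i$ of a fixed dimension $m$, with $n/2+1\leqslant m<n$, such that the manifolds $Y_i=\Gamma_{0,P_i}\backslash P_i$ satisfy $\lambda_1(Y_i)\to0$.

Assume first that a proper periodic subspace $P'$ contains translates of infinitely many $P_i$. We may then suppose that $P_i\subseteq P'$ for all $i$. The $\Gamma_0$-translates of $P'$ form a locally finite family, so only finitely many of them contain a given $P_i$. Hence $\Gamma_{0,P'}\cap\Gamma_{0,P_i}$ has finite index in $\Gamma_{0,P_i}$. The corresponding finite cover of $Y_i$ is a closed totally geodesic submanifold of $\Gamma_{0,P'}\backslash P'$, and its dimension $m$ is at least $\frac12\dim P'+1$. This contradicts the induction hypothesis.

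So no such $P'$ exists. In particular $M$ has infinitely many maximal proper closed totally geodesic submanifolds of dimension at least two, and $\Gamma_0$ is arithmetic by Theorem~\ref{thm:BFMS}. Choose a torsion-free congruence lattice $\Gamma\subseteq G$ commensurable with $\Gamma_0$, and a normal subgroup $\Gamma'$ of finite index in $\Gamma$ contained in $\Gamma_0$.

Commensurable lattices have the same periodic subspaces, and a $\Gamma$-orbit of subspaces meets only finitely many $\Gamma_0$-orbits. The hypothesis of Proposition~\ref{prop:MS} therefore holds for $\Gamma$. Writing $P_i=x_i\Hy^m$, we see that the orbits $\Omega_i=\Gamma\backslash\Gamma x_iH$ equidistribute. The manifold $(\Gamma'\cap x_iHx_i^{-1})\backslash P_i$ is both a component of $\Omega_i'/K_H$ and a finite cover of $Y_i$. Thus
\[
\lambda(\Omega_i)\leqslant\lambda_1(Y_i)\longrightarrow0,
\]
contrary to Theorem~\ref{thm:key}.
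\end{proof}

\subsection{Isoperimetric inequalities}
The Cheeger constant $\mathfrak h(Y)$ is the infimum of $\mathrm{area}(\partial U)/\vol(U)$ over the smoothly bounded regions $U\subseteq Y$ with $0<\vol(U)\leqslant\frac12\vol(Y)$.

\begin{proof}[Proof of Corollary~\ref{corA}]
For a closed hyperbolic $m$-manifold, Buser's inequality \cite{Bu} states that
\[
\lambda_1(Y)\leqslant2(m-1)\,\mathfrak h(Y)+10\,\mathfrak h(Y)^2.
\]
So (1) follows from Theorem~\ref{thmA}.

For (2), let $M_\xi\to M$ be the double cover defined by $\xi$. If $\xi|_Y\neq0$, the induced double cover $Y_\xi\to Y$ is connected, and it is a closed totally geodesic submanifold of $M_\xi$. A closed smooth hypersurface $W\subseteq Y$ dual to $\xi|_Y$ is the zero set of a transverse section of the associated real line bundle. On $Y_\xi$ this section becomes a function which is odd under the deck involution. The region where it is positive has volume $\vol(Y)$, and its boundary has area $2\,\mathrm{area}(W)$. Hence
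\[
\mathrm{area}(W)\geqslant\tfrac12\,\mathfrak h(Y_\xi)\vol(Y).
\]
It remains to apply (1) to each of the finitely many manifolds $M_\xi$.
\end{proof}

\end{document}
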